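\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\mean}{{\mathfrak m}}
\newcommand{\ac}{{\mathrm{ac}}}
\newcommand{\TV}{{\mathrm{TV}}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\allowdisplaybreaks \numberwithin{equation}{section}

\begin{document}

\title[Phase-Dependent Absolutely Continuous Spectrum]{Limit-Periodic Schr\"odinger Operators With Phase-Dependent Absolutely Continuous Spectrum}
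\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In every dimension $d \ge 2$ we construct a limit-periodic Schr\"odinger operator with purely absolutely continuous spectrum such that almost every operator in its hull is exponentially localized. Hence the theorem of Kotani and Last--Simon on the constancy of the absolutely continuous spectrum fails beyond dimension one. The construction uses an inverse spectral KAM scheme in which all eigenvalues are prescribed.
\end{abstract}

\maketitle

\section{Introduction}

We prove the following theorem.

\begin{theorem}\label{t.main}
For every $d \ge 2$, there is a limit-periodic Schr\"odinger operator in $\ell^2(\Z^d)$ with purely absolutely continuous spectrum such that almost every operator in its hull has an orthonormal basis of exponentially decaying eigenfunctions.
\end{theorem}

In one dimension this is impossible. Kotani \cite{K97} and Last and Simon \cite{LS99} proved that all operators in the hull of a one-dimensional almost periodic Schr\"odinger operator have the same absolutely continuous spectrum. In arbitrary dimension, ergodicity gives this for almost all of them \cite{KS80}. The passage from ``almost all'' to ``all'' uses one-dimensional tools, and as far as we know it has remained open whether the conclusion holds for $d \ge 2$. Theorem~\ref{t.main} answers this question in the negative.

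The classical example of dependence on the phase is due to Jitomirskaya and Simon \cite{JS94}. There, almost sure point spectrum is replaced by singular continuous spectrum at exceptional phases, so the spectrum stays singular. In Theorem~\ref{t.main}, all of it becomes absolutely continuous.

\medskip

We fix some terminology. A bounded \emph{potential} $V : \Z^d \to \R$ defines the \emph{Schr\"odinger operator} $H_V = \Delta + V$,
\begin{equation}\label{e.oper}
[H_V \psi](n) = \sum_{|m-n| = 1} \psi(m) + V(n) \psi(n),
\end{equation}
where $|n| = |n_1| + \cdots + |n_d|$. The \emph{hull} $\Omega$ of $V$ is the closure of the set of its translates in $\ell^\infty(\Z^d)$, and $V$ is \emph{almost periodic} if $\Omega$ is compact. In that case $\Omega$ carries a unique translation invariant probability measure $\mathbb P$, and $\sigma_\ac(H_\omega)$ equals a fixed set $\Sigma_\ac$ for $\mathbb P$-almost every $\omega$. The \emph{density of states measure} is the $\mathbb P$-average of the spectral measure of $H_\omega$ and $\delta_0$; its distribution function is the \emph{IDS}. A \emph{limit-periodic} potential is a uniform limit of potentials that are periodic in every coordinate direction.

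Theorem~\ref{t.main} is contained in the following more detailed statement.

\begin{theorem}\label{t.precise}
For every $d \ge 2$ and every sufficiently large $a$, there is a limit-periodic $V : \Z^d \to \R$ with the following properties.
\begin{itemize}
\item[(a)] The spectrum of $H_V$ is $[0,da]$, and it is purely absolutely continuous.
\item[(b)] For $\mathbb P$-almost every $\omega$, the operator $H_\omega$ has an orthonormal basis of eigenfunctions, each of which is $O(e^{-|n|})$. Moreover,
\begin{equation}\label{e.dynloc}
\int_\Omega \sup_{t \in \R} \big| \langle \delta_n, e^{-itH_\omega} \delta_m \rangle \big| \, d\mathbb P(\omega) \le C e^{-|n-m|}, \qquad n,m \in \Z^d.
\end{equation}
\item[(c)] The density of states measure is the $d$-fold convolution of the uniform distribution on $[0,a]$. In particular, the IDS is Lipschitz continuous.
\end{itemize}
\end{theorem}

Thus the inclusion $\sigma_\ac(H_\omega) \subseteq \Sigma_\ac$ can fail. A much softer argument shows that the opposite inclusion can fail too, and that quasi-periodic potentials also provide counterexamples. We write $\T = \R/\Z$.

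\begin{theorem}\label{t.reverse}
For every $d \ge 2$, there are irrational numbers $\alpha_1, \ldots, \alpha_d$ and continuous functions $f_1, \ldots, f_d : \T \to \R$ such that the operator with potential $\sum_{i=1}^d f_i(\theta_i + n_i \alpha_i)$ has purely absolutely continuous spectrum for almost every $\theta \in \T^d$, and purely singular spectrum for $\theta = 0$.
\end{theorem}

Our starting point is the idea by which Damanik and Fillman \cite{DF19} obtained a Lipschitz continuous IDS. Using the inverse KAM method of P\"oschel \cite{P83}, one prescribes the eigenvalues of a uniformly localized operator, in such a way that each dyadic interval receives the eigenvalues labeled by exactly one residue class. We use this structure to repair an operator after damaging it. We insert a long periodic stretch into the potential and repeat it sparsely. The displaced eigenvalues are sorted back into the dyadic intervals, and a small correction of the potential then restores both the original eigenvalues and uniform localization. This can be done infinitely often. A typical phase hardly notices the inserted stretches, while one particular phase lies at the center of all of them.

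Section~\ref{s.2} contains the inverse spectral theorem. Section~\ref{s.3} analyzes one inserted defect, and Section~\ref{s.4} carries out the repair. The theorems are proved in Section~\ref{s.5}.

\medskip

Some comments are in order.

(1) All three pure spectral types occur in the hull of Theorem~\ref{t.main}. By Simon \cite{S95}, the set of $\omega$ without eigenvalues and the set of $\omega$ without absolutely continuous spectrum are $G_\delta$ sets. Here both are dense, so a generic $H_\omega$ has purely singular continuous spectrum. For P\"oschel's original examples, in contrast, localization holds on the entire hull \cite{DG11, DG13}.

(2) Our potentials are separable, $V(n) = V_1(n_1) + \cdots + V_d(n_d)$, so their spectral measures are convolutions. Separable limit-periodic potentials were used in \cite{DFG19} to produce thin spectra, and absolutely continuous convolutions of singular measures appear in spectral theory in \cite{BS00, DGS15}. We let $V_1$ and $V_2$ imitate periodic potentials on alternating ranges of scales. This is modeled on the classical factorization of Lebesgue measure according to alternating blocks of binary digits. Imitating a periodic operator along a sequence of scales is familiar from work of Last \cite{L96}.

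(3) The one-dimensional operator $H_{V_1}$ has purely singular continuous spectrum, although its IDS equals $E/a$ on $[0,a]$. Indeed, $H_{V_1}$ and $H_{V_2}$ have no absolutely continuous spectrum by \cite{K97, LS99}, and an eigenvalue of $H_{V_1}$ would then give the two-dimensional operator a singular component. It was suggested in \cite{DF19} that a Lipschitz IDS may require pure point spectral measures. For individual almost periodic operators, this is not the case.

(4) We claim no regularity of the functions $f_i$ beyond continuity. Our results do not address analytic potentials with Diophantine frequencies.

\section{An Inverse Spectral Theorem of P\"oschel Type}\label{s.2}

Until Section~\ref{s.5} we work on $\Z$. Sequences and matrices are real, and a sequence is identified with the corresponding diagonal matrix. The letter $p$ always denotes a power of $2$, and $\|\cdot\|$ is the $\ell^2$ norm or the associated operator norm.

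Let $\cL$ be the uniform closure of the set of sequences whose period is a power of $2$. Its elements are the restrictions to $\Z$ of the continuous functions on the group $\Z_2$ of $2$-adic integers. The mean value $\mean_k(v_k)$ of $v \in \cL$ is its Haar integral over $\Z_2$. For a matrix $A = (A_{jk})_{j,k \in \Z}$ and $\gamma \ge 0$, put
\[
\|A\|_\gamma = \sum_{l \in \Z} e^{\gamma |l|} \sup_k |A_{k+l,k}|,
\qquad
|A|_\gamma = \sum_{j,k \in \Z} e^{\gamma|j-k|} |A_{jk}|.
\]
Let $\cB_\gamma$ consist of the matrices with $\|A\|_\gamma < \infty$ all of whose diagonals belong to $\cL$, and let $\cK_\gamma$ consist of those with $|A|_\gamma < \infty$. Both are Banach algebras on which transposition is isometric. We have $\|A\| \le \|A\|_\gamma \le |A|_\gamma$, and both $|AZ|_\gamma$ and $|ZA|_\gamma$ are at most $\|A\|_\gamma |Z|_\gamma$. A matrix $A \in \cB_0$ maps $\cL$ to itself with norm at most $\|A\|_0$.

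For a matrix $U$, define $M(U)$ by $M(U)_{kn} = U_{nk}^2$. Then
\begin{equation}\label{e.M}
\begin{gathered}
\diag(U^\top v U) = M(U) v, \\
\|M(U) - M(U')\|_0 \le (\|U\|_0 + \|U'\|_0) \|U - U'\|_0.
\end{gathered}
\end{equation}
If the columns of $U$ are eigenvectors, $M(U)$ is the formal derivative of the eigenvalues with respect to the potential. A sequence $\nu$ is called \emph{$L$-distal} if
\[
|\nu_j - \nu_k| \ge L^{-1} |j-k|^{-L} \quad \text{for all } j \ne k.
\]

For $U = 1$, the next result is a case of P\"oschel's inverse theorem \cite{P83}, and the proof follows his scheme. We need to start from a general $U$.

\begin{prop}\label{p.inverse}
Given $\gamma > \gamma' > 0$ and $L \ge 1$, there are $\varepsilon_*, C > 0$ with the following property. Let $H \in \cB_\gamma$ be symmetric, let $\nu \in \cL$ be $L$-distal, and let $U \in \cB_\gamma$ be orthogonal, with $M(U)$ invertible in $\cB_0$. Assume that
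\[
\|U\|_\gamma \le L, \qquad \|M(U)^{-1}\|_0 \le L, \qquad \varepsilon := \|U^\top H U - \nu\|_\gamma \le \varepsilon_*.
\]
Then there are $v \in \cL$ and an orthogonal $U' \in \cB_{\gamma'}$ such that $M(U')$ is invertible in $\cB_0$ and
\[
H + v = U' \nu U'^\top, \qquad \|v\|_\infty + \|U' - U\|_{\gamma'} \le C \varepsilon.
\]
\end{prop}

\begin{proof}
We describe one step, allowing the bound $2L$ for $U$ and $M(U)^{-1}$. Put
\[
E = U^\top H U - \nu, \qquad v = -M(U)^{-1} \diag E, \qquad E' = E + U^\top v U.
\]
By \eqref{e.M}, the symmetric matrix $E'$ has zero diagonal, and $\|v\|_\infty + \|E'\|_\gamma \le C\varepsilon$. Let $X_{jk} = E'_{jk}/(\nu_k - \nu_j)$ for $j \ne k$, and $X_{kk} = 0$. Then $X$ is antisymmetric and $[\nu, X] = -E'$. For $0 < \delta < \gamma$, distality gives $X \in \cB_{\gamma - \delta}$ and $\|X\|_{\gamma - \delta} \le C \delta^{-L} \varepsilon$. Replace $H$ by $H + v$ and $U$ by $Ue^X$. The new error is
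\[
e^{-X} (\nu + E') e^X - \nu = \int_0^1 \big( e^{-X} E' e^X - e^{-sX} E' e^{sX} \big) \, ds.
\]
If $\|X\|_{\gamma - \delta} \le 1$, its norm in $\cB_{\gamma - \delta}$ is at most $C \delta^{-L} \varepsilon^2$.

Iterate with the losses $\delta_i = 2^{-i-1}(\gamma - \gamma')$, $i \ge 0$. The errors obey $\varepsilon_{i+1} \le C 2^{iL} \varepsilon_i^2$. For small $\varepsilon_*$, induction gives $\varepsilon_i \le 2^{-(L+1)i} \varepsilon$, so the $i$-th corrections $v$ and $X$ have norm at most $C 2^{-i} \varepsilon$. By \eqref{e.M} and a Neumann series, the bound $2L$ persists at every step and in the limit. The corrections are summable, and the result follows.
\end{proof}

\noindent\textbf{The Prescribed Eigenvalues.} P\"oschel's sequence $\lambda \in \cL$ is
\[
\lambda_k = \sum_{i=1}^\infty b_i(k) 2^{-i}, \qquad b_i(k) \in \{0,1\}, \quad b_i(k) \equiv \lfloor k/2^{i-1} \rfloor + i + 1 \pmod 2.
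\]
We use two known facts, from \cite{P83} and \cite[Section~2]{DF19} respectively:
\begin{gather}
|\lambda_j - \lambda_k| \ge \frac{1}{16|j-k|} \quad \text{for } j \ne k, \label{e.distal} \\
\big\{ k : \lambda_k \in \big[ \tfrac ip, \tfrac{i+1}p \big) \big\} \text{ is one residue class mod } p, \text{ for } 0 \le i < p. \label{e.dyadic}
\end{gather}
Since the digits $b_i(k)$ alternate as soon as $2^{i-1} > |k|$, we also have
\begin{equation}\label{e.edge}
\min(\lambda_k, 1 - \lambda_k) \ge \frac{h(k)}{8}, \qquad \text{where } h(k) = \frac1{1+|k|}.
\end{equation}
Fix a large number $a \ge 1$ and put $\Lambda = a \lambda$.

\begin{definition}
A potential $W \in \cL$ is \emph{admissible} if $H_W = U \Lambda U^\top$, where $U$ is orthogonal, $U \in \cB_\gamma$ for some $\gamma > 1$, and $M(U)$ is invertible in $\cB_0$.
\end{definition}

For large $a$, Proposition~\ref{p.inverse} applies to $H = a^{-1} \Delta + \lambda$, $\nu = \lambda$, $U = 1$, with $\gamma = 3$ and $\gamma' = 2$. It yields an admissible potential $W_* = a(\lambda + v)$.

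The norms $\|U\|_\gamma$ will not stay bounded during our construction. We control instead the averaged quantity
\begin{equation}\label{e.Q}
\cQ(U) = \mean_n \Big( \sum_{m,k} e^{|n-m|} |U_{nk}| |U_{mk}| \Big), \qquad U \in \cB_1.
\end{equation}
It does not change when the columns of $U$ are permuted or multiplied by signs. For admissible $W$ we may therefore denote it by $\cQ(W)$. Shift invariance of the mean gives $\cQ(U) = \sum_{l,l'} e^{|l-l'|} \mean_k (|U_{k+l,k}| |U_{k+l',k}|)$, and hence
\begin{equation}\label{e.Qcont}
|\cQ(U) - \cQ(U')| \le (\|U\|_1 + \|U'\|_1) \sum_l e^{|l|} \, \mean_k \big( |(U - U')_{k+l,k}| \big).
\end{equation}

\section{Taming a Single Defect}\label{s.3}

Fix an admissible $W$, with associated $U$ and $\gamma$, and fix $\beta \in (1,\gamma)$. Let $\rho(n) = e^{-n^2}$. A \emph{defect} is a sequence $u$ such that $u/\rho$ is bounded. No smallness is assumed. We show that every defect can be changed slightly so that $H_{W+u}$ has a well-behaved eigenbasis $T$ with $M(T)$ invertible.

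\begin{definition}
A defect $u$ is \emph{$L$-tame} if $H_{W+u} = T \mu T^\top$, where $T$ is orthogonal, $\mu$ is an $L$-distal sequence, and
\begin{equation}\label{e.tame}
|T_{nk} - U_{nk}| \le L e^{-\beta(|n| + |k|)}, \qquad |\mu_k - \Lambda_k| \le L e^{-|k|}.
\end{equation}
It is \emph{tame} if it is $L$-tame for some positive integer $L$.
\end{definition}

The first lemma is a quantitative form of the principle that dense point spectrum survives a local perturbation for almost every coupling; compare \cite{dRJLS96, H87, SW86}.

\begin{lemma}\label{l.tame}
If $u$ is a defect, then $u + s\rho$ is tame for almost every $s \in [0,1]$.
\end{lemma}

\begin{proof}
Put $K = U^\top (u + s\rho) U$ and $A = \Lambda + K$. Then $|K_{jk}| \le C e^{-\gamma(|j| + |k|)}$. Let $K_N$ and $B_N$ be the compressions of $K$ and $A$ to the indices $|k| < N$.

\smallskip

\emph{Step 1. For almost every $s$ and all sufficiently large $N$,}
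\begin{equation}\label{e.nonres}
\dist(\Lambda_{\pm N}, \sigma(B_N)) \ge N^{-6}.
\end{equation}
Fix a sign and write $B_N - \Lambda_{\pm N} = D + K_N$. The matrix $D$ is diagonal, and $\|D^{-1}\| \le 32N$ by \eqref{e.distal}. The compression of $U^\top \rho U$ is positive definite; let $F$ be its square root, so that $\|F\| \le 1$. Since $|u| \le C\rho$, we have $K_N = F(Z+s)F$, where $Z$ is symmetric, independent of $s$, and $\|Z\| \le C$. Thus
\[
D + K_N = F(Y+s)F, \qquad Y = F^{-1} D F^{-1} + Z.
\]
The symmetric matrix $Y$ has fewer than $2N$ eigenvalues. Hence $\|(Y+s)^{-1}\| \le N^3$ outside a set of $s$ of measure at most $4N^{-2}$. For such $s$, the identity
\[
(D + K_N)^{-1} = D^{-1} - D^{-1} K_N D^{-1} + D^{-1} F (Z+s) (Y+s)^{-1} (Z+s) F D^{-1}
\]
gives $\|(D+K_N)^{-1}\| \le CN^5$. The Borel--Cantelli lemma yields \eqref{e.nonres}. From now on we fix such an $s$, and constants may depend on it.

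\smallskip

\emph{Step 2. Diagonalization.} Let $A_N$ be the direct sum of $B_N$ and the restriction of $\Lambda$ to $|k| \ge N$. Then $\|A_{N+1} - A_N\| \le Ce^{-\gamma N}$ and $A_N \to A$. Fix a large $N_0$. By Weyl's inequality, the eigenvalues $\mu_k^N$ of $A_N$, $N \ge N_0$, can be labeled so that
\[
\mu_k^N = \Lambda_k \quad \text{for } |k| \ge N, \qquad |\mu_k^{N+1} - \mu_k^N| \le C e^{-\gamma N} \quad \text{for all } k.
\]
Suppose $j \ne k$, $|j| \le |k|$ and $|k| \ge N_0$. For $N = |k|$, \eqref{e.nonres} and \eqref{e.distal} give $|\mu_j^N - \mu_k^N| \ge |k|^{-6}$. The later changes add up to $O(e^{-\gamma|k|})$, so
\begin{equation}\label{e.gaps}
|\mu_j^N - \mu_k^N| \ge \tfrac12 |k|^{-6} \quad \text{for all } N \ge |k|.
\end{equation}
In particular, if $N_0 \le |k| \le N$, then $\mu_k^N$ is a simple eigenvalue of the restriction of $A_N$ to $[-N,N]$, at distance at least $N^{-6}/2$ from the other eigenvalues of that restriction. With a suitable choice of sign, its unit eigenvector $\phi_k^N$ therefore satisfies $\|\phi_k^{N+1} - \phi_k^N\| \le CN^6 e^{-\gamma N}$. Here $\phi_k^N = \delta_k$ for $N \le |k|$.

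It follows that $\mu_k = \lim_N \mu_k^N$ exists for all $k$, that $\phi_k = \lim_N \phi_k^N$ exists for $|k| \ge N_0$, and that $\sum_{|k| \ge N_0} \|\phi_k^N - \phi_k\| \to 0$. The projections onto the orthogonal complements of $\{\phi_k^N\}_{|k| \ge N_0}$ thus converge in norm. They have rank $2N_0 - 1$ and commute with $A_N$. So the limit projection has the same rank, commutes with $A$, and the eigenvalues of $A$ on its range are the $\mu_k$ with $|k| < N_0$. We obtain an orthonormal basis $\{\phi_k\}_{k \in \Z}$ with $A\phi_k = \mu_k \phi_k$ and
\begin{equation}\label{e.close}
\|\phi_k - \delta_k\| \le C (1+|k|)^6 e^{-\gamma|k|}, \qquad |\mu_k - \Lambda_k| \le C e^{-\gamma|k|}.
\end{equation}
Eigenvalues of a Schr\"odinger operator on $\Z$ are simple, so the $\mu_k$ are distinct. Together with \eqref{e.gaps}, this gives
\begin{equation}\label{e.gaps2}
|\mu_j - \mu_k| \ge c (|j| + |k|)^{-6} \quad \text{for all } j \ne k.
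\end{equation}

\emph{Step 3. Tameness.} Let $r = |j-k| \ge 1$ and let $C'$ be a large constant. If $\min(|j|,|k|) \ge C'r$, then $|\mu_j - \mu_k| \ge 1/(32r)$ by \eqref{e.distal} and \eqref{e.close}. Otherwise $|j| + |k| \le (2C'+1)r$, and we use \eqref{e.gaps2}. Hence $\mu$ is $L$-distal for some $L$.

Let $G$ be the orthogonal matrix with columns $\phi_k$. The eigenvalue equation reads
\[
(\mu_k - \mu_j) G_{jk} = K_{jk} + \langle K\delta_j, \phi_k - \delta_k \rangle + (\Lambda_j - \mu_j) G_{jk}.
\]
For $j \ne k$, \eqref{e.close} bounds the right-hand side by $C(1+|k|)^6 e^{-\gamma(|j|+|k|)}$. Also, $1 - G_{kk} = \frac12 \|\phi_k - \delta_k\|^2$. Using \eqref{e.gaps2} and $\beta < \gamma$, we find $|(G-1)_{jk}| \le Ce^{-\beta(|j|+|k|)}$. Since $\|U\|_\beta < \infty$, the matrix $T = UG$ satisfies \eqref{e.tame}.
\end{proof}

For a tame defect, $M(T) - M(U)$ belongs to $\cK_0$ and is therefore compact. So $M(T)$ is a Fredholm operator of index zero on $\ell^2(\Z)$. The next lemma removes its kernel by tilting the potential. The commutator in the proof is the one that generates the Toda flows \cite{F74}.

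\begin{lemma}\label{l.nondeg}
For every defect $u_0$ and every $\eta \in (0,1)$, there is a tame defect $u$ with $|u - u_0| \le \eta\rho$ for which $M(T)$ is invertible on $\ell^2(\Z)$.
\end{lemma}

\begin{proof}
\emph{Step 1. A base point.} For $R \ge 1$, let $w_R(n) = \arctan n$ if $|n| \le R$, and $w_R(n) = 0$ otherwise. Consider
\[
u = u_0 + s\rho + \sum_{R=1}^\infty t_R w_R,
\]
where $s, t_1, t_2, \ldots$ are independent and uniformly distributed in compact subintervals of $[0,1]$, chosen so that always $|u - u_0| \le \eta\rho/2$. By Lemma~\ref{l.tame}, $u$ is almost surely tame. The pairs $(T,\mu)$ satisfying \eqref{e.tame} form a norm compact set, so the parameters for which $u$ is $L$-tame form a closed set. Each section of this set in the variable $t_R$ has at most countably many isolated points. By Fubini's theorem, we can therefore fix $u$ and $L$ such that $u$ is $L$-tame and, for every $R$, the defect $u + t w_R$ is $L$-tame along some sequence of nonzero $t$ tending to $0$. Put $H = H_{W+u}$.

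\smallskip

\emph{Step 2. A direction.} Let $\cN$ be the space of symmetric Hilbert--Schmidt matrices that commute with $H$ and have zero diagonal. As $H$ has simple eigenvalues,
\[
\cN = \{ T g T^\top : g \in \ell^2(\Z), \ M(T)^\top g = 0 \}
\]
for any $T$ as in the definition of tameness. Thus $\cN$ has finite dimension. The quadratic forms
\[
q_R(\Gamma) = \sum_{n < m} \big( w_R(m) - w_R(n) \big) \Gamma_{nm}^2
\]
converge on $\cN$ as $R \to \infty$. The limit is positive definite, because $\arctan$ is strictly increasing. Fix $R$ such that $q_R$ is positive definite on $\cN$, and put $w = w_R$.

\smallskip

\emph{Step 3. Differentiation.} Along the sequence from Step 1, write $H + tw = T_t \mu_t T_t^\top$ as in the definition of $L$-tameness. After passing to a subsequence, $(T_t, \mu_t)$ converges in norm to a pair $(T,\mu)$ that exhibits $u$ as $L$-tame. Put $G = T^\top T_t$, and write $\hat A = T^\top A T$ for any matrix $A$. Then $G \to 1$ in norm, and $|(G-1)_{jk}| \le Ce^{-|j|-|k|}$ by \eqref{e.tame}. Moreover,
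\[
(\mu_{t,k} - \mu_j) G_{jk} = t (T^\top w T_t)_{jk}, \qquad |(T^\top w T_t)_{jk}| \le Ce^{-|j|-|k|}.
\]
The case $j = k$ gives $\|\mu_t - \mu\|_\infty \le C|t|$. For $j \ne k$, the quantity
\[
(\mu_k - \mu_j) \frac{G_{jk}}{t} = (T^\top w T_t)_{jk} - \frac{\mu_{t,k} - \mu_k}{t} \, G_{jk}
\]
is therefore bounded by $Ce^{-|j|-|k|}$ and tends to $\hat w_{jk}$. By distality and dominated convergence, the off-diagonal part of $G/t$ converges in Hilbert--Schmidt norm to the matrix $X$ with entries
\[
X_{jk} = \frac{\hat w_{jk}}{\mu_k - \mu_j} \quad (j \ne k), \qquad X_{kk} = 0.
\]
On the diagonal, $\sum_k (1 - G_{kk}) \le \sum_{j \ne k} G_{jk}^2 = O(t^2)$. Hence $T_t = T + tTX + o(t)$ and
\begin{equation}\label{e.Mdiff}
M(T_t) = M(T) + tM' + o(t), \qquad M'_{kn} = 2T_{nk}(TX)_{nk},
\end{equation}
both in Hilbert--Schmidt norm.

\smallskip

\emph{Step 4. Invertibility.} It suffices to show that $M(T_t)$ is invertible for all small $t$ in our sequence, since $u + tw$ is then the required defect. Suppose not. The index is zero, so along a subsequence there are unit vectors $g_t$ with $M(T_t)^\top g_t = 0$. Then $M(T)^\top g_t \to 0$. Since $M(T)$ is Fredholm, a further subsequence converges to a unit vector $g$ with $M(T)^\top g = 0$. Thus $\Gamma = T g T^\top$ is a nonzero element of $\cN$.

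Let $\Gamma_+$ and $\Gamma_-$ be its strictly upper and lower triangular parts, and put $Y = \Gamma_+ - \Gamma_-$. Since $\Gamma = \Gamma_+ + \Gamma_-$ commutes with $H$,
\[
[H,Y] = 2[H,\Gamma_+] = -2[H,\Gamma_-].
\]
As $H$ is tridiagonal, this matrix is both upper and lower triangular. It is therefore a diagonal matrix $v$, and $v \in \ell^2(\Z)$. We have $\hat v_{jk} = (\mu_j - \mu_k) \hat Y_{jk}$, so in particular $M(T) v = \diag \hat v = 0$. Using $\hat Y_{kk} = 0$, we compute
\begin{align*}
\langle g, M'v \rangle
& = 2 \sum_{j,k} g_k \hat v_{jk} X_{jk}
= -2 \sum_{j,k} g_k \hat Y_{jk} \hat w_{jk}
= -2 \tr(w Y \Gamma) \\
& = -2 \sum_{n,m} w(n) \sgn(m-n) \Gamma_{nm}^2
= 2 q_R(\Gamma) > 0.
\end{align*}
But \eqref{e.Mdiff} and $M(T)v = 0$ give $\langle g, M'v \rangle = \lim t^{-1} \langle g_t, M(T_t) v \rangle = 0$, a contradiction.
\end{proof}

\section{Putting the Eigenvalues Back}\label{s.4}

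We now repeat a defect periodically and return to the class of admissible potentials. For $Z \in \cK_\gamma$, define the $p$-periodic matrix $Z^{[p]}$ by
\[
Z^{[p]}_{jk} = \sum_{i \in \Z} Z_{j+ip,k+ip}.
\]
This applies in particular to summable sequences. Clearly,
\begin{equation}\label{e.per}
\|Z^{[p]}\|_\gamma \le |Z|_\gamma, \qquad \sum_l e^{\gamma|l|} \, \mean_k \big( |Z^{[p]}_{k+l,k}| \big) \le \frac{|Z|_\gamma}{p}.
\end{equation}

\begin{lemma}\label{l.repair}
Let $W$ be admissible. Let $u$ be a tame defect such that $M(T)$ is invertible on $\ell^2(\Z)$ and $\sigma(H_{W+u}) \subseteq [0,a]$. Then for all large $p$ there are admissible potentials $W_p$ such that, as $p \to \infty$,
\[
\|W_p - W - u^{[p]}\|_\infty \to 0 \quad \text{and} \quad \cQ(W_p) \to \cQ(W).
\]
\end{lemma}

\begin{proof}
Let $T, \mu, L$ be as in the definition of tameness, and fix $1 < \gamma_2 < \gamma_1 < \beta$. Constants in this proof do not depend on $p$.

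\smallskip

\emph{Step 1. Approximate eigenvectors.} For $\tau \ge 0$, give the algebra $\cA_\tau = \cB_\tau \oplus \cK_\tau$ the norm $\|A\|_\tau + |Z|_\tau$, and define $\Phi_p : \cA_\tau \to \cB_\tau$ by $\Phi_p(A+Z) = A + Z^{[p]}$. These maps are contractions and commute with transposition. For fixed $X,Y \in \cA_\tau$, we have
\begin{equation}\label{e.asymp}
\begin{gathered}
\|\Phi_p(XY) - \Phi_p(X)\Phi_p(Y)\|_\tau \to 0, \\
\|\Phi_p(M(X)) - M(\Phi_p(X))\|_0 \to 0.
\end{gathered}
\end{equation}
Indeed, both expressions vanish for large $p$ when $X$ and $Y$ are each the sum of a periodic band matrix and a finitely supported matrix. Such sums are dense, and multiplication and $M$ are Lipschitz on bounded sets.

The matrices $T$, $\mu$ and $H_{W+u}$ belong to $\cA_{\gamma_1}$ by \eqref{e.tame}. Next, $M(T)$ is invertible in $\cA_0$. To see this, write $M(T) = M(U)(1+Z)$ with $Z \in \cK_0$. Then $1 + Z$ is invertible on $\ell^2(\Z)$, and
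\[
(1+Z)^{-1} - 1 = -Z + Z(1+Z)^{-1}Z \in \cK_0,
\]
because $|ZBZ|_0 \le \|B\| \, |Z|_0^2$ for every bounded operator $B$.

By \eqref{e.asymp}, both $\Phi_p(T)^\top \Phi_p(T)$ and $\Phi_p(T)\Phi_p(T)^\top$ tend to $1$ in $\cB_{\gamma_1}$. For large $p$, the matrix
\[
T_p = \Phi_p(T) \big( \Phi_p(T)^\top \Phi_p(T) \big)^{-1/2} \in \cB_{\gamma_1}
\]
is therefore orthogonal, and $\|T_p - \Phi_p(T)\|_{\gamma_1} \to 0$. The products of $M(T_p)$ and $\Phi_p(M(T)^{-1})$, in either order, tend to $1$ in $\cB_0$. Thus, for large $p$,
\begin{equation}\label{e.approx}
\begin{gathered}
\|T_p\|_{\gamma_1} + \|M(T_p)^{-1}\|_0 \le C, \\
\|T_p^\top H_{W + u^{[p]}} T_p - \Phi_p(\mu)\|_{\gamma_1} \to 0.
\end{gathered}
\end{equation}

\emph{Step 2. Sorting.} Let $I = \{-p/2, \ldots, p/2 - 1\}$. By \eqref{e.dyadic}, for $x \in [0,a]$ the number of $k \in I$ with $\Lambda_k \le x$ is $px/a + O(1)$. By \eqref{e.tame}, $|\mu_k - \Lambda_k| \le 1/p$ with $O(\log p)$ exceptions. So the number of $k \in I$ with $\mu_k \le x$ is $px/a + O(\log p)$. All $\mu_k$ lie in $[0,a]$ by hypothesis. Matching the two families in increasing order, we obtain a permutation $\pi$ of $I$ with
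\[
\Lambda_{\pi(k)} = \mu_k + O(p^{-1} \log p), \qquad k \in I.
\]
Extend it to $\Z$ by $\pi(k+p) = \pi(k) + p$, and define $\nu \in \cL$ by $\nu_k = \Lambda_{\pi(k)}$.

By \eqref{e.dyadic}, $\Lambda$ varies by at most $a/p$ on each residue class mod $p$. In view of \eqref{e.tame}, this gives $\Phi_p(\mu)_{k+ip} = \mu_k + O(1/p)$ for $|k| \le 3p/4$ and $i \in \Z$. Consequently,
\begin{equation}\label{e.sorted}
\begin{gathered}
\|\nu - \Phi_p(\mu)\|_\infty = O(p^{-1}\log p), \\
\nu_{k+ip} = \mu_k + O(p^{-1}\log p) \quad \text{for } |k| \le 3p/4, \ i \in \Z.
\end{gathered}
\end{equation}

We claim that $\nu$ is $L'$-distal with $L'$ independent of $p$. Let $r = |j-k| \ge 1$. If $r \le p^{1/(2L)}$, a common shift by a multiple of $p$ moves $j$ and $k$ into $[-3p/4,3p/4]$. Since $\mu$ is $L$-distal and $r^{-L} \ge p^{-1/2}$, \eqref{e.sorted} gives $|\nu_j - \nu_k| \ge (2L)^{-1} r^{-L}$ for large $p$. If $r > p^{1/(2L)}$, then $|\pi(j) - \pi(k)| \le r + 2p \le 3r^{2L}$, and \eqref{e.distal} gives $|\nu_j - \nu_k| \ge r^{-2L}/48$. This proves the claim.

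\smallskip

\emph{Step 3. Correction.} By \eqref{e.approx} and \eqref{e.sorted}, Proposition~\ref{p.inverse} applies to $H_{W+u^{[p]}}$, $T_p$ and $\nu$, with constants independent of $p$ and with $\varepsilon \to 0$. It gives $W_p \in \cL$ and an orthogonal $T_p' \in \cB_{\gamma_2}$, with $M(T_p')$ invertible in $\cB_0$, such that
\[
H_{W_p} = T_p' \nu T_p'^\top, \qquad \|W_p - W - u^{[p]}\|_\infty + \|T_p' - T_p\|_{\gamma_2} \to 0.
\]
Write $\nu = \Pi \Lambda \Pi^\top$, where the permutation matrix $\Pi$ is a $p$-periodic band matrix. Then $T_p'\Pi \in \cB_{\gamma_2}$, and $M(T_p'\Pi) = \Pi^\top M(T_p')$ is invertible in $\cB_0$. So $W_p$ is admissible, and $\cQ(W_p) = \cQ(T_p')$. Finally, $T_p' - U - (T-U)^{[p]} \to 0$ in $\cB_1$. Hence $\cQ(T_p') \to \cQ(U)$ by \eqref{e.Qcont} and \eqref{e.per}.
\end{proof}

The following proposition summarizes the one-dimensional part of the paper. It is essential that $P$ is chosen before $R$ and $\eta$.

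\begin{prop}\label{p.surgery}
Let $W$ be admissible and $\delta > 0$. There is a periodic $P \in \cL$ with $\|P - W\|_\infty < \delta$ such that, for all $R, \eta > 0$, some admissible $W'$ satisfies
\[
\|W' - W\|_\infty < \delta, \qquad \max_{|n| \le R} |W'(n) - P(n)| < \eta, \qquad \cQ(W') < \cQ(W) + \eta.
\]
\end{prop}

\begin{proof}
For small $\epsilon > 0$, apply Proposition~\ref{p.inverse} to $H_W$, $U$ and $\nu = (1-2\epsilon)\Lambda + \epsilon a$. We obtain a potential in $\cL$, at distance $O(\epsilon)$ from $W$, whose operator has spectrum in $[\epsilon a, (1-\epsilon)a]$. Approximating it by a periodic one, we find $P$ with $\|P - W\|_\infty < \delta$ and $\sigma(H_P) \subset (0,a)$.

Recall the sequence $h$ from \eqref{e.edge}. For some $c > 0$, we have the operator inequalities
\begin{equation}\label{e.hardy}
ch \le H_P \le a - ch, \qquad ch \le H_W \le a - ch.
\end{equation}
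For $H_P$ this is clear. For $H_W$, note that $\|h^{1/2} U h^{-1/2}\| \le \|U\|_1$, so that $h \le \|U\|_1^2 \, U h U^\top$. Now use $h/8 \le \Lambda \le a - h/8$, which follows from \eqref{e.edge}.

We may assume that $R$ is a large integer. Let $\vartheta(n)$ equal $0$ for $|n| \le R$, equal $\pi/2$ for $|n| \ge 2R$, and be linear in $|n|$ in between. Put $f = \cos\vartheta$, $g = \sin\vartheta$ and $u_0 = f^2(P - W)$. Then
\[
H_{W+u_0} = f H_P f + g H_W g + \mathcal E,
\]
where the only nonzero entries of the symmetric matrix $\mathcal E$ are $\mathcal E_{n,n+1} = \mathcal E_{n+1,n} = 1 - \cos(\vartheta(n+1) - \vartheta(n))$. Thus $\pm\mathcal E \le 3R^{-2} \chi_{[-2R,2R]} \le 9R^{-1} h$. For large $R$, \eqref{e.hardy} yields
\[
\tfrac c2 h \le H_{W+u_0} \le a - \tfrac c2 h.
\]

Choose $\eta' > 0$ smaller than each of $1$, $\eta$, $c/2$ and $\delta - \|u_0\|_\infty$. Lemma~\ref{l.nondeg} gives a tame $u$ with $|u - u_0| \le \eta'\rho$ and $M(T)$ invertible. Since $\rho \le h$, we have $\sigma(H_{W+u}) \subseteq [0,a]$, so Lemma~\ref{l.repair} applies. As $p \to \infty$, $u^{[p]} \to u$ pointwise and $\|u^{[p]}\|_\infty \to \|u\|_\infty < \delta$. Also, $|W + u - P| \le \eta'$ on $[-R,R]$. Hence $W' = W_p$ has the required properties for large $p$.
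\end{proof}

\section{Proofs of the Theorems}\label{s.5}

For a bounded $V : \Z \to \R$, let $\kappa_{V,n}$ be the spectral measure of $H_V$ and $\delta_n$. Each of its moments is a polynomial in finitely many values of $V$. So $\kappa_{V,n}$ depends weakly continuously on $V$ with respect to bounded pointwise convergence. If $V$ is periodic, $\kappa_{V,n}$ is absolutely continuous. For a separable potential $V_1(n_1) + \cdots + V_d(n_d)$, the spectral measure of $\delta_n$ is $\kappa_{V_1,n_1} * \cdots * \kappa_{V_d,n_d}$.

\begin{lemma}\label{l.conv}
Let $\kappa$ be an absolutely continuous probability measure on $\R$. If $V_j \to V$ boundedly and pointwise, then $\|\kappa_{V_j,n} * \kappa - \kappa_{V,n} * \kappa\|_\TV \to 0$.
\end{lemma}

\begin{proof}
If $\kappa$ has a continuous density of compact support, the densities of the convolutions converge boundedly and pointwise, and they are supported in a common compact set. The general case follows by approximating the density in $L^1$.
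\end{proof}

\begin{proof}[Proof of Theorems~\ref{t.main} and~\ref{t.precise}]
We construct admissible potentials $W_j$, numbers $0 < \epsilon_j \le 2^{-j}$, and periodic potentials $P_j$, where $P_j$ is given by Proposition~\ref{p.surgery} for $W = W_j$ and $\delta = \epsilon_j$. All these potentials will lie in the ball $\mathbb B$ of radius $2$ about $W_*$ in $\ell^\infty(\Z)$. Start with $W_1 = W_2 = W_*$ and $\epsilon_1 = \epsilon_2 = 1/4$.

Suppose the construction is complete up to the index $j+1$. Since $P_{j+1}$ is periodic, Lemma~\ref{l.conv} provides $R_j$ and $0 < \eta_j \le 2^{-j-2}$ such that
\begin{equation}\label{e.TV}
\|\kappa_{P,n} * \kappa_{P_{j+1},m} - \kappa_{P_j,n} * \kappa_{P_{j+1},m}\|_\TV \le 2^{-j}, \qquad |n|,|m| \le j,
\end{equation}
whenever $P \in \mathbb B$ and $|P - P_j| < 2\eta_j$ on $[-R_j,R_j]$. Let $W_{j+2}$ be the potential $W'$ that Proposition~\ref{p.surgery} associates with $W_j$, $P_j$, $R_j$ and $\eta_j$. Put $\epsilon_{j+2} = \eta_j$ and choose $P_{j+2}$ accordingly. Then \eqref{e.TV} holds with $P = P_{j+2}$.

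Since $\|W_{j+2} - W_j\|_\infty$ and $\|P_j - W_j\|_\infty$ are less than $2^{-j}$, the uniform limits
\[
V_1 = \lim_{j \to \infty} W_{2j+1} = \lim_{j \to \infty} P_{2j+1}, \qquad V_2 = \lim_{j \to \infty} W_{2j} = \lim_{j \to \infty} P_{2j}
\]
exist in $\cL$. Put $V_i = W_*$ for $3 \le i \le d$, and $V(n) = V_1(n_1) + \cdots + V_d(n_d)$. Then $V$ is limit-periodic. Each $V_i$ is a uniform limit of admissible potentials $W$ with $\cQ(W) \le C_* := \cQ(W_*) + 1$. For $x \in \Z_2$ and $W \in \cL$, write $W^x = W(x + \cdot)$. The hull of $V$ consists of the potentials $V_1^{x_1}(n_1) + \cdots + V_d^{x_d}(n_d)$, and $\mathbb P$ is the image of Haar measure on $\Z_2^d$.

\smallskip

\emph{Part (a).} An admissible potential has spectrum $[0,a]$. Hence so does each $V_i$, and $\sigma(H_V) = [0,da]$. For fixed $n$ and $m$, \eqref{e.TV} shows that the absolutely continuous measures
\[
\kappa_{P_1,n} * \kappa_{P_2,m}, \quad \kappa_{P_3,n} * \kappa_{P_2,m}, \quad \kappa_{P_3,n} * \kappa_{P_4,m}, \quad \kappa_{P_5,n} * \kappa_{P_4,m}, \quad \ldots
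\]
form a Cauchy sequence in total variation. Their weak limit $\kappa_{V_1,n} * \kappa_{V_2,m}$ is therefore absolutely continuous. Further convolutions preserve this property, so every $\delta_n$, $n \in \Z^d$, lies in the absolutely continuous subspace of $H_V$.

\smallskip

\emph{Part (b).} For a bounded potential $W$ on $\Z$, put
\[
Q_W(n,m) = \sup_F |\langle \delta_n, F(H_W) \delta_m \rangle|, \qquad q(W) = \sum_m e^{|m|} Q_W(0,m),
\]
where $F$ runs over the continuous functions $\R \to \mathbb C$ with $|F| \le 1$. The function $q$ is lower semicontinuous on $\ell^\infty(\Z)$.

If $W$ is admissible, then $Q_W(n,m) \le \sum_k |U_{nk}||U_{mk}|$. So for $x \in \Z$, the number $q(W^x)$ is bounded by the value at $x$ of the sequence that is averaged in \eqref{e.Q}. That sequence belongs to $\cL$, so the bound extends to all $x \in \Z_2$ by semicontinuity. Hence $\int q(W^x) \, dx \le \cQ(W)$. Semicontinuity and Fatou's lemma now give
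\begin{equation}\label{e.fatou}
\int_{\Z_2} q(V_i^x) \, dx \le C_*, \qquad 1 \le i \le d.
\end{equation}
By translation invariance, $\int Q_{V_i^x}(n,m) \, dx \le C_* e^{-|n-m|}$. The propagator of a separable operator is the tensor product of the one-dimensional propagators, so \eqref{e.dynloc} follows.

For almost every $x$, \eqref{e.fatou} also gives $Q_{V_i^x}(n,m) \le C_{x,n} e^{-|n-m|}$ for all $n$ and $m$. The orbit of each $\delta_n$ under the unitary group of $H_{V_i^x}$ is then precompact, so the spectrum is pure point by the RAGE theorem. Eigenvalues are simple. Letting $F$ approach the indicator function of an eigenvalue, we see that the normalized eigenfunction obeys $|\psi(n)\psi(m)| \le Q_{V_i^x}(n,m)$. Choosing $n$ with $\psi(n) \ne 0$, we get $\psi(m) = O(e^{-|m|})$. Products of these eigenfunctions form the required basis of $\ell^2(\Z^d)$.

\smallskip

\emph{Part (c).} This is a version of the computation in \cite{DF19}. For admissible $W$ and continuous $F$, shift invariance of the mean and \eqref{e.dyadic} give
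\[
\mean_n \langle \delta_n, F(H_W) \delta_n \rangle
= \sum_l \mean_k \big( U_{k+l,k}^2 F(\Lambda_k) \big)
= \mean_k \big( F(\Lambda_k) \big)
= \frac1a \int_0^a F(E) \, dE.
\]
The identity between the outer terms passes to uniform limits of potentials, and hence holds for each $V_i$. The density of states measure of $V$ is the convolution of those of the $V_i$.
\end{proof}

For the remaining theorem we use the following result of Damanik and Gorodetski \cite{DGo16}: every bounded potential on $\Z$ has arbitrarily small perturbations in $\ell^\infty(\Z)$ for which the Schr\"odinger operator has pure point spectrum.

\begin{proof}[Proof of Theorem~\ref{t.reverse}]
Given data $(f_i,\alpha_i)_{i=1}^d$, let $\kappa_\theta$ be the spectral measure of $\delta_0$ for the operator with phase $\theta \in \T^d$. We start with $f_i = 0$ and $\alpha_i = 0$ and modify the data in stages, keeping the $\alpha_i$ rational. Then every $\kappa_\theta$ is absolutely continuous at every stage.

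At stage $j$ we are given a tolerance $0 < \epsilon_j \le 2^{-j-1}$. Choose potentials $\tilde V_i$ with pure point spectrum such that $\sup_n |\tilde V_i(n) - f_i(n\alpha_i)| < \epsilon_j$. All potentials that occur are bounded by $1$. Convolutions of pure point measures are pure point. So there is an open set $G_j \subset \R$ of Lebesgue measure less than $2^{-j}$ such that
\begin{equation}\label{e.concentrate}
(\kappa_{V_1,n_1} * \cdots * \kappa_{V_d,n_d})(G_j) > 1 - 2^{-j}, \qquad n \in \Z^d, \ |n| \le j,
\end{equation}
holds with $V_i = \tilde V_i$. Since $G_j$ is open, weak continuity provides $R$ and $\eta > 0$ such that \eqref{e.concentrate} holds whenever $\|V_i\|_\infty \le 1$ and $|V_i - \tilde V_i| < \eta$ on $[-R,R]$ for all $i$.

We now modify $(f_i,\alpha_i)$ for one $i$ at a time. Let $\alpha' \ne \alpha_i$ be rational and close to $\alpha_i$. The points $n\alpha' \in \T$ with $|n| \le R$ are then distinct, and $|f_i(n\alpha') - \tilde V_i(n)| < \epsilon_j$ at these points. Hence there is $f' \in C(\T)$ such that
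\[
\|f' - f_i\|_\infty < \epsilon_j, \qquad f'(n\alpha') = \tilde V_i(n) \quad \text{for } |n| \le R,
\]
and $f' = f_i$ outside the $|\alpha' - \alpha_i|$-neighborhood of these points. As $\alpha' \to \alpha_i$, we have $f'(\theta_i + n\alpha') \to f_i(\theta_i + n\alpha_i)$ for every $n$ and every irrational $\theta_i$. Since $d \ge 2$, there is at least one other factor in $\kappa_\theta$, and it is absolutely continuous. By Lemma~\ref{l.conv} and dominated convergence, we can choose $\alpha'$ with $|\alpha' - \alpha_i| < \epsilon_j$ so that the new measures $\kappa'_\theta$ satisfy
\begin{equation}\label{e.avTV}
\int_{\T^d} \|\kappa'_\theta - \kappa_\theta\|_\TV \, d\theta < 2^{-j}.
\end{equation}
We also require $\alpha'$ to differ from the $j$-th rational number in a fixed enumeration. Replace $(f_i,\alpha_i)$ by $(f',\alpha')$ and go on to the next $i$.

Choose all later tolerances so small that the limiting data still satisfy $|f_i(n\alpha_i) - \tilde V_i(n)| < \eta$ on $[-R,R]$, and that the limiting $\alpha_i$ still differ from the $j$-th rational number. In the limit, the $f_i$ are continuous and the $\alpha_i$ are irrational.

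By \eqref{e.avTV}, for almost every $\theta$ the measures $\kappa_\theta$ converge in total variation. The limit is absolutely continuous and, by weak continuity, it is the spectral measure of $\delta_0$ for the limiting operator. Translation invariance of Lebesgue measure on $\T^d$ gives the same conclusion for every $\delta_n$. At $\theta = 0$, on the other hand, \eqref{e.concentrate} holds for every $j$. So the spectral measure of each $\delta_n$ is carried by $\limsup_j G_j$, which has Lebesgue measure zero.
\end{proof}

\end{document}
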